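\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\N{\mathbb N}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\A{\mathbb A}\def\K{\mathbb K}
\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cX{\mathcal X}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{Algebraic independence and subsequences of holonomic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Ax--Schanuel type for holonomic sequences of arbitrary order.
We show that such sequences, read along increasing sequences of indices of linear
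growth, are algebraically independent, unless two of the indices are affinely related
or one of the sequences is, on some arithmetic progression, an exponential polynomial
with rational function coefficients. We also bound the number of exceptional indices
with a power saving. As a consequence, we determine the holonomic sequences that can
be computed by doubling formulas, as the Fibonacci numbers can. The proof compares the
singularities and the simple Galois quotients of linear difference systems with
different steps.
\end{abstract}

\maketitle

\section{Introduction}

A sequence $a\colon\N\to\C$ is \emph{holonomic}, or P-recursive, if
\begin{equation}\label{eq:rec}
p_d(n)a(n+d)+\cdots+p_1(n)a(n+1)+p_0(n)a(n)=0
\end{equation}
for some polynomials $p_i$, not all zero. Such a recurrence links terms at a bounded
distance from each other. When the $p_i$ are constant, distant terms are linked as
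well. For instance, the Fibonacci numbers satisfy $F_{2n}=F_n(2F_{n+1}-F_n)$, and
doubling formulas of this kind produce the $N$th term in $O(\log N)$ arithmetic
operations \cite{Fi}. For a general holonomic sequence, the best known algorithms
need about $\sqrt N$ operations \cite{CC,BGS}. This raises two questions. Which
holonomic sequences have doubling formulas? More generally, when can distant terms of
holonomic sequences be algebraically related?

Answers are known for special families. Ablinger and Schneider \cite{AbS} determined
the algebraic relations between cyclotomic harmonic sums. Functional transcendence
results for the Gamma function are due to Eterovi\'c, Padgett, and Zhao \cite{EPZ} and
to Di Vizio and Pellarin \cite{DVP}. In arbitrary order, the closest result we know is
that of Adamczewski, Dreyfus, Hardouin, and Wibmer \cite[Theorem 4.1]{ADHW}: if an
irrational series $f\in\C((1/x))$ satisfies a recurrence of the form \eqref{eq:rec}
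and $h\notin\Q$, then the translates $f(x+jh)$, $j\in\N$, are algebraically
independent. That theorem deals with formal series and with an operator commuting
with the shift. We are not aware of an earlier answer to either question for general
holonomic sequences.

In this paper we answer the first question, and we answer the second one for
increasing indices of linear growth. Nothing is assumed about the order, the
singularities, or the Galois group of the recurrences.

\subsection{Statement of our main result}

A sequence is \emph{elementary} if, for large $n$, it is a finite sum
$\sum_j r_j(n)\lambda_j^n$ with $r_j\in\C(x)$ and $\lambda_j\in\C^*$. It is
\emph{nowhere elementary} if none of its subsequences along arithmetic progressions is
elementary. If $u$ is elementary and not eventually zero, then
$0<\limsup|u(n)|\rho^{-n}n^{-s}<\infty$ for some $\rho>0$ and $s\in\Z$. Hence the
factorials and the harmonic, Catalan, and Ap\'ery numbers are nowhere elementary.

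Our main result may be viewed as a discrete counterpart of Ax's theorem \cite{Ax}.

\begin{thm}\label{thm:main}
Let $a_1,\dots,a_m$ be nowhere elementary holonomic sequences. There is a finite set
$\Omega\subset\Q_{>0}$ with the following property. Let
$\theta_1,\dots,\theta_m\colon\N\to\N$ be strictly increasing maps such that
$\theta_i(n)=O(n)$ and
\[
|\theta_i(n)-\omega\theta_j(n)|\longrightarrow\infty
\qquad(i\neq j,\ \omega\in\Omega).
\]
Then, for every nonzero $Q\in\C[x,X_1,\dots,X_m]$, the set of $n$ such that
\[
Q\bigl(n,a_1(\theta_1(n)),\dots,a_m(\theta_m(n))\bigr)=0
\]
has density zero.

Moreover, if $a_1=\dots=a_m=a$, there is an integer $e\geq1$, depending only on $a$,
such that one can take $\Omega=\{1\}$ whenever
$\theta_1(n)\equiv\dots\equiv\theta_m(n)\bmod e$ for all $n$.
\end{thm}

\begin{rem}
Indices at a bounded distance have to be excluded because of \eqref{eq:rec}. The pair
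$n!$, $(2n)!$ shows that ratios $\omega\neq1$ occur. The sequence given by $a(2n)=n!$
and $a(2n+1)=(2n)!$ satisfies $a(4n)=a(2n+1)$, so the congruence condition cannot be
dropped.
\end{rem}

We will prove a more precise statement. A \emph{chain} is a set of points
$\theta=(\theta_0,\dots,\theta_m)\in\N^{m+1}$ that can be listed in such a way that
every coordinate is strictly increasing. The \emph{upper density} of a chain $Z$ is
$\limsup|Z\cap[0,N]^{m+1}|/N$. Let $Q(\theta;X_1,\dots,X_m)$ be a polynomial in the
$X_i$ whose coefficients are polynomials in $\theta$ and in finitely many characters
$\chi_l(\theta)$, where $\chi_l\colon\Z^{m+1}\to\C^*$. A solution of
\begin{equation}\label{eq:Q}
Q\bigl(\theta;a_1(\theta_1),\dots,a_m(\theta_m)\bigr)=0
\end{equation}
is \emph{nondegenerate} if $Q(\theta;X_1,\dots,X_m)$ is not the zero polynomial. An
\emph{$\Omega$-hyperplane} is a hyperplane $\theta_i=\omega\theta_j+c$, with
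$1\leq i\neq j\leq m$, $\omega\in\Omega$, and $c\in\Q$.

\begin{thm}\label{thm:chains}
Let $a_1,\dots,a_m$ be nowhere elementary holonomic sequences. There is a finite set
$\Omega\subset\Q_{>0}$ such that, for every $Q$ as above and every chain $Z$ of
nondegenerate solutions of \eqref{eq:Q}, the following properties hold.
\begin{itemize}
\item[(i)] If $Z$ has positive upper density, so has its intersection with some
$\Omega$-hyperplane.
\item[(ii)] If $Z\subset[0,N]^{m+1}$ and every $\Omega$-hyperplane contains at most
$M$ points of $Z$, where $M,N\geq1$, then $|Z|\leq CN^{1-\delta}M^{\delta}$. Here $C$
and $\delta>0$ depend only on $Q$ and on the $a_i$.
\end{itemize}
\end{thm}

\begin{ex}
Let $a(n)=\sum_k\binom nk^2\binom{n+k}k^2$ and let $p_n$ be the $n$th prime. A
nontrivial polynomial relation between
\[
n,\quad a(n),\quad a(n+\lfloor\sqrt n\rfloor),\quad a(\lfloor\sqrt2\,n\rfloor),
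\quad a(p_n)
\]
holds for only $O(N^{1-\varepsilon})$ integers $n\leq N$, for some $\varepsilon>0$.
Indeed, the indices are $O(N\log N)$, and one can take $M=O(\sqrt N)$ in (ii), using
the Brun--Titchmarsh inequality for the pairs involving $p_n$.
\end{ex}

\subsection{Application to doubling formulas}

Taking $\theta_i(n)=ien$ in Theorem \ref{thm:main}, we obtain the following.

\begin{cor}
If $a$ is holonomic and nowhere elementary, then the sequences $a(n)$, $a(2n)$,
$a(3n),\dots$ are algebraically independent over $\C(n)$.
\end{cor}

A doubling formula may also involve auxiliary quantities and case distinctions. We say
that $a$ has a \emph{doubling scheme} if there are vectors $w(n)\in\C^s$, with first
coordinate $a(n)$, and finitely many rational maps $\C^s\dashrightarrow\C^s$, such
that for all large $n$ each of $w(2n)$ and $w(2n+1)$ is the value at $w(n)$ of one of
these maps. The other coordinates of $w$, and the rule that selects the map, are
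arbitrary.

\begin{thm}\label{thm:doubling}
A holonomic sequence has a doubling scheme if and only if it is elementary.
\end{thm}

Let us point out two limits of these results. Theorem \ref{thm:doubling} concerns
algorithms that read the binary digits of the index with a bounded number of
registers, and it gives no lower bound for general arithmetic circuits. Also, our
method does not reach indices as sparse as $n^2$.

\subsection{Organization of the paper}

Section \ref{sec:galois} recalls the Galois theory that we need. In Section
\ref{sec:aux}, we study two invariants of difference systems and collect some lemmas.
The three theorems above are proved in Section \ref{sec:proof}.

\section{Galois theory of linear difference equations}\label{sec:galois}

Our reference for this section is \cite{vdPS}.

\subsection{Picard--Vessiot fields}

Let $k$ be an algebraically closed field of characteristic zero, and let $\tau$ be the
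$k$-automorphism of $k(t)$ given by $\tau(t)=t+1$. We identify a system $\tau(Y)=AY$
with its matrix $A\in\GL_d(k(t))$. The systems $A$ and $\tau(T)AT^{-1}$, for
$T\in\GL_d(k(t))$, are \emph{equivalent}. A \emph{Picard--Vessiot field} for $A$ is a
difference field $L=k(t)(Y)$, with $Y\in\GL_d(L)$, $\tau(Y)=AY$, and $L^\tau=k$. We let
$\Gal(L)$ denote the group of its automorphisms over $k(t)$ that commute with $\tau$.

\begin{prop}[{\cite[Chapter 1]{vdPS}}]\label{prop:PV}
Let $L$ be a Picard--Vessiot field.
\begin{itemize}
\item[(i)] The group $\Gal(L)$ is a connected algebraic subgroup of $\GL_d(k)$, acting
by right multiplication on $Y$. Its fixed field is $k(t)$, and its dimension is the
transcendence degree of $L$ over $k(t)$.
\item[(ii)] If $F\subset L$ is also a Picard--Vessiot field, then restriction defines
a surjective morphism $\Gal(L)\to\Gal(F)$.
\item[(iii)] Isomorphism classes of representations of $\Gal(L)$ correspond to
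equivalence classes of systems having a fundamental matrix in $L$. This respects
direct sums, tensor products, duals, and subquotients.
\end{itemize}
\end{prop}

Connectedness in (i) comes from the fact that $\tau$ extends to no proper finite
extension of $k(t)$. We also recall that every representation of a linear algebraic
group is obtained from a faithful one by the operations listed in (iii).

\subsection{Holonomic sequences}

Let $\cS$ be the ring of complex sequences modulo those that are eventually zero, with
the shift $\phi$. It contains $K=\C(x)$, where $x$ is the sequence $(n)$. A
\emph{solution ring} is a subring $K[Y,\det Y^{-1}]$ of $\cS$, where $Y\in\GL_d(\cS)$
and $\phi(Y)Y^{-1}\in\GL_d(K)$. Every holonomic sequence lies in a solution ring. Such
a ring is a Picard--Vessiot ring \cite[Proposition 4.1]{vdPS}, hence a finite product
of domains that $\phi$ permutes cyclically \cite[Corollary 1.16]{vdPS}. We call a
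sequence \emph{connected} if it lies in a solution ring that is a domain.

\begin{lemma}\label{lem:connected}
If $a$ is holonomic, there is $e\geq1$ such that the sequences $a(en+\rho)$,
$0\leq\rho<e$, are connected. Every multiple of $e$ has the same property.
\end{lemma}

\begin{proof}
Let $a$ lie in a solution ring that is a product of $e$ domains. The corresponding
idempotents are $e$-periodic, nonzero, and orthogonal, so they are the indicator
functions of the classes modulo $e$. Thus $u\mapsto u(en+\rho)$ identifies one of the
factors with a solution ring, which proves the first assertion.

Now let $u$ belong to a solution ring that is a domain. If $u$ vanishes on a
progression of step $v$, then $u\,\phi(u)\cdots\phi^{v-1}(u)=0$, so $u=0$. Restriction
to a progression is therefore injective on this ring, and the second assertion
follows.
\end{proof}

Let $a\neq0$ be connected. The fraction field of a domain as in the definition is a
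Picard--Vessiot field. The Galois conjugates of $a$ span a finite-dimensional
$\C$-vector space $V$. Choose a basis $u_1=a,u_2,\dots,u_d$ of $V$. The Casorati matrix
$Y=(\phi^{i-1}u_j)$ is invertible, and $A=\phi(Y)Y^{-1}$ is Galois invariant, so
$A\in\GL_d(K)$. We attach to $a$ the data
\begin{equation}\label{eq:data}
A,\qquad Y,\qquad L=K(Y),\qquad G=\Gal(L).
\end{equation}
By construction, $Y_{11}=a$, the orbit $Ga$ spans $V$, and $G$ acts faithfully on $V$.

The polynomials vanishing at $(n,Y(n))$ for all large $n$ form a prime ideal. It
defines an irreducible affine variety $X$ with function field $L$. For $n$ large, the
point $(n,Y(n))$ lies on $X$, the matrix $A(n)$ is defined and invertible, and
$Y(n+1)=A(n)Y(n)$. By the proof of Lemma \ref{lem:connected}, these points remain
Zariski dense in $X$ when $n$ is restricted to an arithmetic progression.

\section{Auxiliary results}\label{sec:aux}

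\subsection{Singular classes and slope}

For $A\in\GL_d(k(t))$ and integers $p<q$, we set
\[
A_{p,q}(t)=A(t+q-1)\cdots A(t+p+1)A(t+p).
\]
Let $\cO_\xi\subset k(t)$ be the local ring at $\xi\in k\cup\{\infty\}$. For
$\xi\in k$, the class $\xi+\Z$ is \emph{ordinary} if $A_{p,q}\in\GL_d(\cO_\xi)$
whenever $-p$ and $q$ are large. The other classes form a finite set
$\Sing(A)\subset k/\Z$, which we also view as a subset of $k$. These are essentially
the finite singularities of van Hoeij \cite{vH}.

The degree of a rational function is that of its numerator minus that of its
denominator. The degree of a matrix is the largest degree of its entries. By
subadditivity, the \emph{slope}
\[
\kappa(A)=\lim_{n\to\infty}\frac1n\deg A_{0,n}
\]
exists. Both $\Sing(A)$ and $\kappa(A)$ are unchanged under equivalence and under
extension of $k$.

For $v\geq1$ and $c\in k$, we set $A^{(v,c)}(t)=A_{0,v}(vt+c)$. Since
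$(A^{(v,c)})_{p,q}(t)=A_{vp,vq}(vt+c)$, we have
\begin{equation}\label{eq:scale}
\Sing(A^{(v,c)})=\{\xi\mid v\xi+c\in\Sing(A)\},\qquad
\kappa(A^{(v,c)})=v\,\kappa(A).
\end{equation}

We let $\Psi$ denote the semilinear bijection $\ell\mapsto\tau(\ell)A$ of the space
$k(t)^d$ of row vectors. A lattice $\Lambda$ in this space is \emph{stable} if
$\Psi(\Lambda)=\Lambda$.

\begin{lemma}\label{lem:sing}
The following properties hold.
\begin{itemize}
\item[(i)] Let $U\subset k$ be a union of classes, and let $\cO$ be the ring of
rational functions without poles in $U$. Then $U\cap\Sing(A)=\emptyset$ if and only if
there is a stable $\cO$-lattice.
\item[(ii)] Direct sums, tensor products, duals, and subquotients create no new
singular class.
\item[(iii)] For $h\geq1$, one has $\Sing(A^{\otimes h})=\Sing(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
The ring $\cO$ is principal. A basis of a stable lattice makes $A$ equivalent to a
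matrix in $\GL_d(\cO)$, so all classes in $U$ are ordinary. Conversely, assume that
they are ordinary. For $\xi\in U$, the lattice
\[
\Lambda_\xi=\Psi^n(\cO_{\xi+n}^d)=\cO_\xi^dA_{0,n}
\]
does not depend on $n$ for $n$ large, and $\Psi(\Lambda_{\xi+1})=\Lambda_\xi$. It equals
$\cO_\xi^d$ if $\xi+\N$ contains no pole of $A^{\pm1}$. By ordinariness, it also equals
$\cO_\xi^d$ if $\xi+\N$ contains all the poles of $A^{\pm1}$ in $\xi+\Z$. Only finitely
many $\xi$ remain, so $\bigcap_{\xi\in U}\Lambda_\xi$ is a stable $\cO$-lattice. This
proves (i).

Each operation in (ii) takes stable lattices to stable lattices. For (iii), note that
the smallest valuation of an entry of $B^{\otimes h}$ is $h$ times that of $B$, and
apply this to $B=A_{p,q}^{\pm1}$.
\end{proof}

\subsection{Systems without singular classes}

We call $A$ \emph{elementary} if $k(t)^d$ is spanned over $k(t)$ by a
finite-dimensional $k$-subspace stable under $\Psi$. Constant systems are elementary.

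Let $y$ be a solution of an elementary system in a difference ring containing $k(t)$.
The map $\ell\mapsto\ell y$ intertwines $\Psi$ and $\tau$, so the entries of $y$ are
$k(t)$-linear combinations of generalized eigenvectors of $\tau$ with nonzero
eigenvalues. By induction on $s$, an element killed by $(\tau-\lambda)^s$ has the form
$\sum_{j<s}t^ju_j$ with $\tau(u_j)=\lambda u_j$. Hence the entries of $y$ are
$k(t)$-linear combinations of eigenvectors of $\tau$. This has two consequences.
\emph{Solutions in $\cS$ of an elementary system are elementary sequences, and a
Picard--Vessiot field of an elementary system has a commutative Galois group.}

\begin{lemma}\label{lem:elem}
Assume that $\Sing(A)=\emptyset$. If $\kappa(A)\leq0$, then $A$ is elementary. This is
the case if $A$ has a Picard--Vessiot field with a solvable Galois group.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sing}, there is a stable $k[t]$-lattice $\Lambda$. In particular,
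$\deg\det A=0$. By the cyclic vector lemma \cite[Appendix B]{HS}, $A$ is equivalent to a
companion matrix $B$, with last row $(b_0,\dots,b_{d-1})$, and $\deg b_0=0$. Set
\[
\mu=\max_i\frac{\deg b_i}{d-i}\geq0,\qquad
D=\operatorname{diag}(1,t^\mu,\dots,t^{(d-1)\mu}).
\]
Over the field of Puiseux series in $1/t$, we have
$\tau(D)^{-1}BD=t^\mu(B_0+\cdots)$, where the omitted terms have negative degree and
$B_0$ is a constant companion matrix with nonzero last row. Since $B_0$ is not
nilpotent, $\kappa(A)=\mu$.

If $\kappa(A)\leq0$, it follows that $B\in\GL_d(\cO_\infty)$, so there is a stable
$\cO_\infty$-lattice $\Lambda_\infty$. The $k$-space $\Lambda\cap t^N\Lambda_\infty$ is
finite-dimensional and stable, and it contains a basis of $\Lambda$ for large $N$.
Thus $A$ is elementary.

If the Galois group is solvable, the Lie--Kolchin theorem allows us to take $A$
triangular. By Lemma \ref{lem:sing}, each diagonal entry has as many zeros as poles in
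every class, so it has the form $\lambda\tau(g)/g$ with $\lambda\in k^*$. We may
therefore take the diagonal to be constant. Then $\deg A_{0,n}$ is bounded, and
$\kappa(A)=0$.
\end{proof}

\subsection{Compatible difference systems}

We use the following theorem of Sch\"afke and Singer \cite[Theorem 13]{SS}. \emph{Let
$B\in\GL_d(\C(t))$ and $h\in\C\setminus\Q$. If $\tau(T)B=B(t+h)T$ for some
$T\in\GL_d(\C(t))$, then $B$ is equivalent to a constant matrix.} Its use for
excluding simple Galois groups goes back to \cite{ArS} and \cite[Section 4.2]{ADHW}.

\begin{lemma}\label{lem:SS}
Let $B,B'\in\GL_d(\C(t))$, let $k\supset\C$, and let $c\in k\setminus\C$. If $B(t+c)$
and $B'(t)$ are equivalent over $k(t)$, then they are elementary.
\end{lemma}

\begin{proof}
There is a $\C$-automorphism of $k$ sending $c$ to $c+\sqrt2$. Applying it, we see
that $B(t+c+\sqrt2)$ is also equivalent to $B'(t)$. Hence $B(t)$ and $B(t+\sqrt2)$ are
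equivalent over $k(t)$. Specializing the coefficients of the gauge matrix, we find
that they are equivalent over $\C(t)$, and the theorem above applies.
\end{proof}

\subsection{Simple quotients and chains}

The next lemma is the familiar commutator argument behind criteria of
Goursat--Kolchin--Ribet type (see \cite[Section 1.8]{Ka}).

\begin{lemma}\label{lem:goursat}
Let $\pi$ be a morphism from a group $\Gamma$ onto a noncommutative simple group $S$.
Let $N_1,\dots,N_r$ be normal subgroups of $\Gamma$ whose intersection lies in
$\ker\pi$. Then some $N_i$ lies in $\ker\pi$.
\end{lemma}

\begin{proof}
Otherwise $\pi(N_i)=S$ for all $i$. The group $[N_1,[N_2,\dots,N_r]]$ then maps onto
$S$, although it is contained in $\bigcap N_i$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $Z\subset[0,N]^{m+1}$ be a chain with $|Z|\geq\max(2,N/H)$, where $H\geq1$, and set
$H'=4(m+1)H$. There is a vector $v$ with coordinates in $[1,H']$ such that
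$\theta+v\in Z$ for at least $|Z|/(4H'^{\,m+1})$ points $\theta\in Z$.
\end{lemma}

\begin{proof}
There are at least $|Z|/2$ differences between consecutive points of $Z$. They have
positive coordinates, and their $\ell^1$-norms add up to at most $(m+1)N$. So at most
$|Z|/4$ of them have norm larger than $H'$. The others take at most $H'^{\,m+1}$
values.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Our main goal in this section is the following statement.

\begin{thm}\label{thm:connected}
The conclusions of Theorem \ref{thm:chains} hold if $a_1,\dots,a_m$ are connected and
not elementary. If moreover they are all equal, one can take $\Omega=\{1\}$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:chains} and \ref{thm:main}]
Choose $e$ as in Lemma \ref{lem:connected}, common to all the $a_i$. Split $Z$ into
classes modulo $e$, and write $\theta=e\theta'+\rho$ on each class. The points
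$\theta'$ form a chain of nondegenerate solutions of an equation of the form
\eqref{eq:Q} for the sequences $a_i(en+\rho_i)$, which are connected and not
elementary. This substitution preserves the ratio $\omega$ of a hyperplane. Theorem
\ref{thm:chains} follows from Theorem \ref{thm:connected}, with $\Omega$ the union of
the sets obtained for the different classes.

For Theorem \ref{thm:main}, apply (i) to the chain of points
$(n,\theta_1(n),\dots,\theta_m(n))$ at which the relation holds. All but finitely many
of them are nondegenerate, and each $\Omega$-hyperplane contains only finitely many.
Under the assumptions of the last assertion, only classes with $\rho_1=\dots=\rho_m$
occur, and for them $\Omega=\{1\}$.
\end{proof}

Until the end of Section \ref{sec:end}, the $a_i$ are connected and not elementary. We
write $A_i$, $Y_i$, $G_i$, and $X_i$ for the objects attached to $a_i$ in
\eqref{eq:data} and after it, and we set $\Sigma_i=\Sing(A_i)$.

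\subsection{The exceptional ratios}\label{sec:omega}

By a simple quotient of $G_i$, we mean a quotient that is a simple group of adjoint
type. There are finitely many, and no new one appears over an algebraically closed
extension of $\C$. For such a quotient $S$, let $A_S$ be a system over $K$
corresponding to the adjoint representation of $S$, and set $\kappa_S=\kappa(A_S)$. We
define $\Omega=\bigcup_j\Omega_j$, where the finite sets $\Omega_j\subset\Q\cap(0,1]$
are as follows.

\begin{itemize}
\item[(a)] \emph{$\Sigma_j$ meets $\Q$.} Choose $\beta_j\in\Sigma_j\cap\Q$ with the
largest denominator $b$. Let $\Omega_j$ consist of the $\omega\in(0,1]$ that lie in
$(b/b')\Z$, where $b'$ is the denominator of a rational element of some $\Sigma_i$.

\item[(b)] \emph{$\Sigma_j$ is nonempty and does not meet $\Q$.} As $\Sigma_j$ is
finite modulo $\Q$, we can choose $\beta_j\in\Sigma_j$ such that
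$\omega\beta_j\notin\Sigma_j+\Q$ for all rational $\omega\in(0,1)$. Let $\Omega_j$
consist of the rational $\omega\in(0,1]$ such that $\omega\beta_j\in\Sigma_i+\Q$ for
some $i$.

\item[(c)] \emph{$\Sigma_j$ is empty.} Since $a_j$ is not elementary, Lemma
\ref{lem:elem} shows that $G_j$ is not solvable. Choose a simple quotient $S_j$ of
$G_j$ with the largest slope. The system $A_{S_j}$ has no singular class by Lemma
\ref{lem:sing}, and its group is not commutative. Hence $\kappa_{S_j}>0$ by Lemma
\ref{lem:elem}. Let $\Omega_j$ consist of the rational numbers in $(0,1]$ of the form
$\kappa_{S_j}/\kappa_S$, where $S$ is a simple quotient of some $G_i$.
\end{itemize}

If the $a_i$ are all equal, these extremal choices give $\Omega=\{1\}$.

\subsection{Invariant subvarieties}

Let $\chi_1,\dots,\chi_r$ be the characters occurring in $Q$. We consider the affine
variety
\[
\cX=\A^1\times X_1\times\dots\times X_m\times\A^r,
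\]
with coordinates $x_0$, $(x_i,Y_i)$, and $z_l$, and we set $y_i=(Y_i)_{11}$. Fix a
sufficiently large integer $n_0\geq1$. Each $\theta$ with coordinates at least $n_0$
gives a point
\[
P(\theta)=\bigl(\theta_0,(\theta_i,Y_i(\theta_i))_i,(\chi_l(\theta))_l\bigr)\in\cX.
\]
Equation \eqref{eq:Q} says that a certain polynomial in $x$, $z$, and $y$, still
denoted by $Q$, vanishes at $P(\theta)$.

For a vector $v=(v_0,\dots,v_m)$ of positive integers, let $\Phi_v$ be the birational
map given by
\[
x_i\mapsto x_i+v_i,\qquad Y_i\mapsto(A_i)_{0,v_i}(x_i)\,Y_i,\qquad
z_l\mapsto\chi_l(v)z_l.
\]
It is a local isomorphism at each $P(\theta)$, and $\Phi_v(P(\theta))=P(\theta+v)$. An
irreducible closed subset $W\subset\cX$ is \emph{invariant} if it contains some point
$P(\theta^0)$ and is mapped into itself by some $\Phi_v$.

\begin{prop}\label{prop:key}
Let $W$ be invariant. If $y_1,\dots,y_m$ are algebraically dependent over $\C(x,z)$ in
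the function field $\C(W)$, then $x_i-\omega x_j$ is constant on $W$ for some
$1\leq i\neq j\leq m$ and $\omega\in\Omega$.
\end{prop}

\begin{proof}
We renumber the sequences so that $v_1\leq\dots\leq v_m$, and we fix $j\geq1$ such that
$y_j$ is algebraic over $\C(x,z,y_1,\dots,y_{j-1})$.

\smallskip
\emph{Step 1. Picard--Vessiot fields.} The map $\Phi_v$ induces an automorphism $\tau$
of $\C(W)$. The algebraic closure $k_1$ of $\C(W)^\tau$ in $\C(W)$ is a finite
extension of $\C(W)^\tau$. Replacing $v$ by a multiple, we may thus assume that
$k_1=\C(W)^\tau$. Let $k$ be an algebraic closure of $k_1$. Then
$\K=\C(W)\otimes_{k_1}k$ is a difference field with constants $k$. Set
\[
t=(x_j-\theta_j^0)/v_j,\qquad c_i=x_i-v_it.
\]
Then $\tau(t)=t+1$ and $c_i\in k$. Evaluating at $P(\theta^0)$, we see that
\begin{equation}\label{eq:ci}
c_i\in\C\ \Longrightarrow\ c_i=\theta_i^0\in\Z.
\end{equation}
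In particular, $c_j\in\Z$. It suffices to find $1\leq i<j$ such that $c_i\in\C$ and
$v_i/v_j\in\Omega_j$.

Since $W$ contains all the points $P(\theta^0+nv)$, it dominates each $X_i$. Hence the
subfield $\C(x_i,Y_i)$ of $\K$ is isomorphic to the Picard--Vessiot field of $a_i$,
with $\tau$ acting as $\phi^{v_i}$. Its constants are algebraic over $\C$, so they lie
in $\C$. A difference subfield is always linearly disjoint, over its own constants,
from the constants of the larger field. It follows that
\[
L_i=k(t)(Y_i)\subset\K
\]
is a Picard--Vessiot field for $B_i=A_i^{(v_i,c_i)}$, of transcendence degree
$\dim G_i$, to which the action of $G_i(\C)$ extends. By Proposition \ref{prop:PV}(i),
$\Gal(L_i)=G_i(k)$. For a simple quotient $S$ of $G_i$, the adjoint representation of
$S(k)$ corresponds to the system $A_S^{(v_i,c_i)}$.

\smallskip
\emph{Step 2. An isogeny.} Consider the Picard--Vessiot fields
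\[
L_0=k(t)(z),\qquad F=L_0L_1\cdots L_{j-1},\qquad F'=FL_j.
\]
The first one comes from a constant diagonal system. Let $\Gamma=\Gal(F')$ and let
$\Delta$ be the kernel of $\Gamma\to\Gal(F)$. As $y_j$ is algebraic over $F$, it is
fixed by the identity component $\Delta^\circ$. This group is normal in $\Gamma$, so it
fixes all the conjugates of $y_j$. These span a faithful representation of
$\Gal(L_j)$. Thus $\Delta^\circ$ acts trivially on $L_j$, and hence on $F'$. We
conclude that $\Delta$ is finite. Since $\Gamma$ is connected, $\Delta$ is central.

\smallskip
\emph{Step 3. The case $\Sigma_j\neq\emptyset$.} Decompose the representation of
$\Gamma$ attached to $B_j$ according to the characters of $\Delta$. The $|\Delta|$th
tensor power of each summand is a representation of $\Gal(F)$. By Proposition
\ref{prop:PV}(iii) and Lemma \ref{lem:sing}, we get
\[
\Sing(B_j)\subset\Sing(B_1)\cup\dots\cup\Sing(B_{j-1}).
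\]
Let $\xi\in\C$ satisfy $v_j\xi\in\Sigma_j$. By \eqref{eq:scale}, there is $1\leq i<j$
such that $v_i\xi+c_i\in\Sigma_i$. As $\Sigma_i\subset\C$, we have $c_i\in\C$, and
\eqref{eq:ci} gives $v_i\xi\in\Sigma_i$. It remains to choose $\xi$.

In case (a) of Section \ref{sec:omega}, choose an integer $u$ coprime to $bv_j$ such
that $u/b\equiv\beta_j\bmod\Z$, and take $\xi=u/(bv_j)$. If $b'$ is the denominator of
$v_i\xi$, then $bv_j$ divides $b'v_i$. Thus $v_i/v_j\in\Omega_j$. In case (b), take
$\xi=\beta_j/v_j$. Then $(v_i/v_j)\beta_j\in\Sigma_i$, and again
$v_i/v_j\in\Omega_j$.

\smallskip
\emph{Step 4. The case $\Sigma_j=\emptyset$.} The surjection
$\Gamma\to G_j(k)\to S_j(k)$ kills the central subgroup $\Delta$, which is the
intersection of the kernels of the maps $\Gamma\to\Gal(L_i)$, $0\leq i<j$. By Lemma
\ref{lem:goursat}, it factors through one of these groups. We have $i\geq1$, because
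$\Gal(L_0)$ is commutative. So $S_j(k)$ is isomorphic, as a quotient of $\Gamma$, to
$S(k)$ for some simple quotient $S$ of $G_i$. Comparing the adjoint representations,
we find that the systems
\[
A_{S_j}^{(v_j,c_j)}(t)\quad\text{and}\quad
A_S^{(v_i,c_i)}(t)=A_S^{(v_i,0)}(t+c_i/v_i)
\]
are equivalent over $k(t)$. By \eqref{eq:scale}, $v_i\kappa_S=v_j\kappa_{S_j}>0$, whence
$v_i/v_j\in\Omega_j$. Furthermore, the first system is defined over $\C(t)$, and it is
not elementary since its Galois group is $S_j(k)$. Lemma \ref{lem:SS} then gives
$c_i\in\C$.
\end{proof}

\begin{cor}\label{cor:key}
Let $W\subset\{Q=0\}$ be invariant, and assume that it contains $P(\theta)$ for some
nondegenerate solution $\theta$. Then all the $\theta$ such that $P(\theta)\in W$ lie
on a single $\Omega$-hyperplane.
\end{cor}

\begin{proof}
Some coefficient of $Q$, viewed as a polynomial in the $y_i$, is nonzero in $\C(W)$.
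Hence Proposition \ref{prop:key} applies.
\end{proof}

\subsection{The general case}\label{sec:end}

We now produce an invariant subvariety by Noetherian descent. This kind of argument is
used for the zeros of a single recurrence in \cite{Me}, and for the dynamical
Mordell--Lang problem in \cite{BGT}.

\begin{proof}[Proof of Theorem \ref{thm:connected}]
After removing the first $n_0$ points of $Z$, we may assume that $P$ is defined on $Z$.
For a closed subset $W\subset\cX$, we set $Z_W=\{\theta\in Z\mid P(\theta)\in W\}$.

Let $W$ be irreducible with $Z_W\neq\emptyset$, and suppose that $\Phi_v$ does not map
$W$ into itself. Since $W$ is cut out by polynomials of degree at most $\deg W$
\cite[Proposition 3]{He}, one of them, say $f$, is such that $f\circ\Phi_v$ does not
vanish identically on $W$. Clearing denominators, we get a polynomial $g$ with
\begin{equation}\label{eq:g}
\begin{gathered}
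\deg g=O(|v|\deg W),\qquad g|_W\neq0,\\
g(P(\theta))=0\quad\text{whenever }\theta\in Z_W\text{ and }\theta+v\in Z_W.
\end{gathered}
\end{equation}

(i) Among the irreducible closed sets $W\subset\cX\cap\{Q=0\}$ such that $Z_W$ has
positive upper density, choose one of minimal dimension. We apply Lemma \ref{lem:chain}
to $Z_W\cap[0,N]^{m+1}$, with $H$ fixed and for infinitely many $N$. This gives a vector
$v$ such that $\{\theta\in Z_W\mid\theta+v\in Z_W\}$ has positive upper density. If
$\Phi_v$ did not map $W$ into itself, a component of $W\cap\{g=0\}$ would contradict
minimality. So $W$ is invariant, and Corollary \ref{cor:key} concludes the proof.

(ii) Assume that $Z\neq\emptyset$, and set $H=2N/|Z|\geq2$. We construct irreducible
closed sets $W_0\supsetneq W_1\supsetneq\cdots$ in $\cX\cap\{Q=0\}$ such that
\[
\deg W_s\leq H^{\gamma_s},\qquad |Z_{W_s}|\geq NH^{-\gamma_s},
\]
where $\gamma_s$ depends only on $s$, $Q$, and the $a_i$. For $W_0$, take a component
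of $\cX\cap\{Q=0\}$ with $|Z_{W_0}|$ maximal. We stop at $W_s$ if $|Z_{W_s}|\leq1$ or if
$W_s$ is invariant. Otherwise, Lemma \ref{lem:chain} provides a vector $v$ with
$|v|=O(H^{\gamma_s})$, and \eqref{eq:g} provides a polynomial $g$ that vanishes at
$P(\theta)$ for $\gg NH^{-(m+2)\gamma_s}$ points $\theta\in Z_{W_s}$. By B\'ezout's
inequality \cite[Theorem 1]{He}, the degrees of the components of $W_s\cap\{g=0\}$ add
up to $O(H^{3\gamma_s})$. We take for $W_{s+1}$ a component containing as many of these
points as possible. The required bounds hold, because $H\geq2$ absorbs the constants.

The construction stops after at most $\dim\cX$ steps. At that stage, $|Z_{W_s}|\leq M$,
either trivially or by Corollary \ref{cor:key}. Hence $N\leq MH^\gamma$ for a constant
$\gamma\geq1$, that is, $|Z|\leq2N^{1-1/\gamma}M^{1/\gamma}$.
\end{proof}

\subsection{Doubling schemes}

\begin{proof}[Proof of Theorem \ref{thm:doubling}]
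If $a(n)=\sum_jr_j(n)\lambda_j^n$ for large $n$, then the vectors
$w(n)=(a(n),n,(\lambda_j^n)_j)$ form a doubling scheme.

Conversely, assume that $a$ has a doubling scheme in $\C^s$ and is not elementary. An
interlacing of elementary sequences is elementary. By Lemma \ref{lem:connected}, some
sequence $a'(n)=a(en+\rho)$ is thus connected and not elementary. Choose $h\geq1$ with
$2^h>\rho$. For $1\leq i\leq s+1$, the vector $w(2^{ih}en+\rho)$ is obtained from
$w(en)$ in $ih$ steps of the scheme. Therefore, for large $n$, the point
\[
\bigl(a'(2^hn),a'(2^{2h}n),\dots,a'(2^{(s+1)h}n)\bigr)\in\C^{s+1}
\]
lies in the image of one of finitely many rational maps defined on $\C^s$. These
images are contained in a single hypersurface. The points
$(n,2^hn,\dots,2^{(s+1)h}n)$, for $n$ large, then form a chain of nondegenerate
solutions of positive upper density, which meets every hyperplane
$\theta_i=\theta_j+c$ at most once. This contradicts Theorem \ref{thm:connected}.
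\end{proof}

\end{document}
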